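\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\NSW}{NSW}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spn}{span}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Weighted Nash Social Welfare under Submodular Utilities:\\
A Factor $2+\eps$ Ascending Auction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Anari, Mai, Oveis Gharan and Vazirani \cite{AMOV18} used a spending-restricted market, in which agents pay for the utility they accrue, to approximate the {\em Nash social welfare (NSW)} within a factor of 2 under separable, piecewise-linear concave utilities. We obtain the factor $2+\eps$ for all monotone submodular utilities, given by value oracles, and for agents with arbitrary weights. The best previous factor was $3.56+\eps$, even for equal weights, and it is NP-hard to beat $e/(e-1)$.

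The algorithm is a deterministic ascending auction. It solves no relaxation and has no rounding step. It also works under an arbitrary matroid constraint, and its factor improves with the curvature of the utilities, down to $e^{1/e}+\eps$ in the additive case.
\end{abstract}

\section{Introduction}

The Nash social welfare of an allocation of indivisible items is the geometric mean of the agents' utilities, or the weighted geometric mean if the agents have different entitlements. It is a standard way to trade efficiency against fairness. It is also delicate to optimize, since one agent who is left with nothing brings the objective to zero.

Cole and Gkatzelis \cite{CG15} obtained the first constant factor for additive utilities and equal weights, by rounding the equilibrium of a market that limits the money spent on each item. Their algorithm was later shown to have factor 2 \cite{CDG17}. Anari, Mai, Oveis Gharan and Vazirani \cite{AMOV18} extended this factor to separable, piecewise-linear concave (SPLC) utilities. Their key idea was to charge an agent for the utility that an item brings her, so that identical items may be sold at different prices. The factor was lowered to $e^{1/e}+\eps$ for additive utilities in \cite{BKV18} and for SPLC utilities in \cite{CCG18}. A further small improvement for additive utilities appeared recently \cite{Vis26}.

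Submodular utilities express decreasing marginal utility without any separability, and progress on them has come from other methods. Garg, Kulkarni and Kulkarni \cite{GKK20} gave an $O(n\log n)$ approximation for $n$ agents and showed that it is NP-hard to beat $e/(e-1)\approx1.582$. For equal weights, Li and Vondr\'ak \cite{LV21} gave the first constant, 380, and Garg, Husi\'c, Li, V\'egh and Vondr\'ak \cite{GHL23} reached $4+\eps$ by matching and local search. Constant factors for arbitrary weights were found by rounding a configuration LP. Feng and Li \cite{FL25} obtained $e^{1/e}+\eps$ for additive utilities. For submodular utilities, Feng, Hu, Li and Zhang \cite{FHLZ25} obtained $233+\eps$, and Bei, Feng, Hu, Li and Zhang \cite{BFH26} obtained $3.56+\eps$. This is the best factor we know of, with or without weights; see \cite{CFH26} for a recent account.

In this paper we show that charging for accrued utility is enough to handle all monotone submodular utilities and all weights, with factor $2+\eps$.

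\subsection{Problem Formulation}

There are $n$ agents, with rational weights $w_a>0$ that sum to 1, and a set $G$ of items. Agent $a$ has a utility function $u_a:2^G\to\mathbb{Q}_{\ge0}$ with $u_a(\emptyset)=0$. We write $u_a(j\mid A)=u_a(A+j)-u_a(A)$. The function is monotone and submodular, that is,
\[
u_a(j\mid A)\ \ge\ u_a(j\mid B)\ \ge\ 0\qquad\text{for all }A\subseteq B\text{ and }j\notin B,
\]
and it is given by a value oracle. The goal is to find disjoint bundles $S_1,\dots,S_n$ that maximize $\prod_a u_a(S_a)^{w_a}$.

It costs us little to work in a more general model. Each agent $a$ has her own set $E_a$ of {\em options}, and $u_a$ is defined on subsets of $E_a$. Let $E$ be the disjoint union of the $E_a$ and let $N=|E|$. A matroid $\M$ on $E$ is given by an independence oracle. For $S\subseteq E$ put $S_a=S\cap E_a$. We seek an independent set $S$ that maximizes
\[
\NSW(S)=\prod_{a=1}^n u_a(S_a)^{w_a},
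\]
and we denote the maximum by $\OPT$. The allocation problem is the case in which the options are agent--item pairs and a set is independent if it uses each item at most once.

The {\em configuration LP} has a variable $y_{aT}$ for each agent $a$ and each $T\subseteq E_a$ with $u_a(T)>0$:
\begin{equation}\label{eq:lp}
\begin{aligned}
\max\quad & \val(y)=\sum_a w_a\sum_T y_{aT}\ln u_a(T)\\
\text{s.t.}\quad & \sum_T y_{aT}=1 \qquad\text{for all }a,\\
& \sum_{a,T}y_{aT}\,\mathbf{1}_T\in\operatorname{conv}\{\mathbf{1}_I: I\text{ independent}\},\\
& y\ge0 .
\end{aligned}
\end{equation}
If $\OPT>0$, its optimum $\LP$ satisfies $e^{\LP}\ge\OPT$. We use this program only as a benchmark.

Finally, $u_a$ has {\em curvature at most} $\kappa\in[0,1]$ if $u_a(j\mid A)\ge(1-\kappa)\,u_a(\{j\})$ whenever $j\notin A$ \cite{CC84}. Additive functions have curvature 0, and every monotone submodular function has curvature at most 1.

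\subsection{Contributions}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a deterministic factor $2+\eps$ approximation algorithm for weighted NSW with monotone submodular utilities. It uses only value queries, and its running time is polynomial in $1/\eps$, the numbers of agents and items, and the bit length of the weights and utility values.
\end{theorem}

We prove a more general statement. Let
\[
\rho(\kappa)=\max_{0<t\le1}\Big(\kappa+\frac1t\Big)^{t}.
\]
This function increases from $\rho(0)=e^{1/e}$ to $\rho(1)=2$.

\begin{theorem}\label{thm:general}
Let $\M$ be any matroid, let all utilities have curvature at most a given rational $\kappa\in[0,1]$, and suppose $\OPT>0$. For every $\eps\in(0,1]$, a deterministic algorithm finds an independent set $S$ with
\[
\NSW(S)\ \ge\ \frac{e^{\LP}}{\rho(\kappa)+\eps}\ \ge\ \frac{\OPT}{\rho(\kappa)+\eps},
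\]
in time polynomial in $1/\eps$, $N$ and the bit length of the data.
\end{theorem}

Theorem~\ref{thm:main} is the case $\kappa=1$, since any allocation is optimal when $\OPT=0$. Theorem~\ref{thm:general} has three further consequences.

First, the integrality gap of the configuration LP, measured as $e^{\LP}/\OPT$, is at most 2 for submodular utilities. It is known to be at least $2^{\ln2}\approx1.617$ \cite{BFH26}.

Second, for additive utilities we get a combinatorial algorithm with the factor $e^{1/e}+\eps$ of \cite{FL25}, now under every matroid. No better factor is possible relative to \eqref{eq:lp}, by the integrality gap in \cite{BFH26}. This case includes weighted NSW with SPLC utilities. There an option is ``the $\ell$-th copy of type $i$ for agent $a$'', and a partition matroid enforces the supply of each type.

Third, the set of allocated items may be required to be independent in a given matroid; it suffices to make all options for the same item parallel. For additive utilities and equal weights, this problem has been studied as a case of determinant maximization \cite{MNST20,BLPS22}. We know of no earlier constant factor for it with submodular utilities.

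We do not determine the optimal factor for submodular utilities. It lies between $e/(e-1)$ and 2 unless $\mathrm{P}=\mathrm{NP}$.

\subsection{Techniques}

\paragraph{Techniques Taken from the Utility Allocation Market.}
Two features of the market of \cite{AMOV18} are the basis of our work. The first is that an agent pays for accrued utility at a single personal rate, an idea that \cite{AMOV18} relate to the price discrimination market of Goel and Vazirani \cite{GV11}. We order each bundle by time of purchase, and we take the utility accrued from an item to be its marginal utility over the earlier items. By submodularity, this quantity can only grow when other items are taken away. So a price that was justified once remains justified.

The second feature is the spending restriction of \cite{CG15}. In the resulting upper bound on the logarithm of the optimum, cheap items are accounted for linearly, through the budgets, and expensive items contribute the logarithms of their prices. We build both regimes into one function $\phi$, which is linear near zero and logarithmic afterwards. An agent with rate $\alpha_a$ bids
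\[
w_a\,\phi\big(\alpha_a\cdot\text{marginal utility}\big).
\]
For $\kappa=1$ the function is $\phi(z)=z/2$ on $[0,1]$ and $\phi(z)=\frac12+\ln\frac{1+z}2$ on $[1,\infty)$. Since the logarithm is inside the bid, bids of agents with different weights can be compared directly.

\paragraph{Techniques Used in the Auction.}
The algorithm of \cite{AMOV18} computes a fractional equilibrium and rounds it through an additive instance. That step relies on separability. We keep the allocation integral throughout, and we let an agent act only while $\alpha_a u_a(S_a)<1$. She then either outbids someone for an item or, if she cannot, raises her rate.

Prices never fall. Therefore the optimality condition that an agent satisfied at her last raise stays valid, even if her bundle has since changed completely. This gives an upper bound on the optimum in terms of the total price. Moreover, an agent exceeds her budget by at most her last purchase, and this bounds the total price by the welfare of the current allocation. The same two inequalities also bound the running time.

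Several ingredients have earlier sources. Integral allocations in which budgets balance up to one item are due to Barman, Krishnamurthy and Vaish \cite{BKV18}, and were used for SPLC utilities in \cite{CCG18}. Auctions with small price increments go back to \cite{DGS86,Ber88}, and were applied to spending-restricted markets in \cite{GHV21}. Pricing by marginal utilities underlies the factor 2 algorithms for the sum of utilities in \cite{LLN06,DNS10}. Evicting the cheapest element of a circuit, with values set by order of arrival, appears in streaming algorithms \cite{CK15,CGQ15}. What is new here is the bid function, the rule that only agents below their budget act, and the resulting analysis.

\subsection{Overview of the Paper}

In Section~\ref{sec:market} we define bids, prices and approximate equilibria, and we show that every such equilibrium has high Nash social welfare. In Section~\ref{sec:auction} we give the auction, prove that it reaches an equilibrium, bound its running time and derive Theorem~\ref{thm:general}. We end with an example showing that the analysis is tight for $\kappa=1$.

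\section{The Market}
\label{sec:market}

We first normalize the instance. Delete the loops of $\M$. We assume $\OPT>0$. This holds exactly when some independent set contains, for each agent, an option of positive utility, which can be tested by matroid intersection.

Divide each $u_a$ by its smallest positive value on a singleton. This changes neither curvature nor approximation ratios. By submodularity, a set of positive utility contains an option of positive utility. Hence every positive value of every $u_a$ now lies in $[1,U]$, where
\[
U=\max\{2,\ u_1(E_1),\dots,u_n(E_n)\}.
\]
Throughout, $\eta\in(0,1/24]$ is a rational accuracy parameter, $\delta=\eta/N$, and $\ln^+x=\ln\max\{1,x\}$.

\subsection{Spending-Restricted Bids}

Let $K$ be the smallest number in $[1+\kappa,\,e]$ for which
\[
c:=\ln K-1+\frac{\kappa}{K}\ \ge\ 0 .
\]
It exists because this expression is increasing in $K$ on the interval and is nonnegative at $K=e$. Either $c=0$ or $K=1+\kappa$. Define
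\[
\phi(z)=\begin{cases}
z/K & \text{if } 0\le z\le K-\kappa,\\
\ln(\kappa+z)-c & \text{if } z\ge K-\kappa .
\end{cases}
\]
For $\kappa=1$ we have $K=2$ and $c=\ln2-\frac12$. For $\kappa=0$ we have $K=e$ and $c=0$.

\begin{lemma}\label{lem:phi}
The following statements hold.
\begin{enumerate}
\item[(a)] The function $\phi$ is increasing and subadditive, with $\phi(0)=0$ and slope at most $1/K$.
\item[(b)] $\ln(\kappa+z)\le c+\phi(z)$ for all $z\ge0$ with $\kappa+z>0$.
\item[(c)] If $0\le r\le1+\eta$ and $g\ge0$, then $r/K+\phi(g)\le 1/K+\eta+\ln^+(r+g)$.
\item[(d)] $c+1/K=\ln\rho(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $z=K-\kappa$ the concave function $\ln(\kappa+z)-c$ has value $(K-\kappa)/K$ and slope $1/K$. So $z/K$ is its tangent there. This gives (b). It also shows that $\phi$ is concave and increasing with initial slope $1/K$. A concave function that vanishes at 0 is subadditive, which gives (a).

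For (c), note first that $\phi(z)\le\ln(1+z)$. For $z\ge K-\kappa$ this follows from $\kappa\le1$ and $c\ge0$. On $[0,K-\kappa]$ the left side is linear, the right side is concave, and the inequality holds at both ends. Now put $s=r+g$. If $s\le1$, then $r/K+\phi(g)\le s/K\le1/K$. If $s>1$ and $r\le1$, then $g=(s-1)+(1-r)$, so the slope bound gives
\[
\frac rK+\phi(g)\ \le\ \frac1K+\phi(s-1)\ \le\ \frac1K+\ln s .
\]
If $r>1$, then $r/K\le1/K+\eta$ and $\phi(g)\le\phi(s-1)\le\ln s$.

For (d), the function $F(t)=t\ln(\kappa+1/t)$ is concave. At $t^*=1/(K-\kappa)\in(0,1]$ its derivative is $c\ge0$, and either $c=0$ or $t^*=1$. So $t^*$ maximizes $F$ on $(0,1]$, and
\[
F(t^*)=t^*\Big(c+\frac{K-\kappa}{K}\Big)=t^*c+\frac1K=c+\frac1K. \qedhere
\]
\end{proof}

Each agent $a$ has a {\em rate} $\alpha_a>0$, which is the analogue of the inverse of her bang-per-buck. When she holds $S_a$, her {\em bid} for an option $j\in E_a$ is
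\begin{equation}\label{eq:bid}
\beta_a(j)=w_a\,\phi\big(\alpha_a\,u_a(j\mid S_a-j)\big).
\end{equation}
She bids on the options she holds as well as on the others. The next lemma bounds the utility of any bundle by the marginal utilities in \eqref{eq:bid}. The decomposition in its proof is standard; see \cite{SVW17}.

\begin{lemma}\label{lem:curv}
If $u$ is monotone and submodular, has curvature at most $\kappa$ and satisfies $u(\emptyset)=0$, then for all sets $A$ and $T$,
\[
u(T)\ \le\ \kappa\,u(A)+\sum_{j\in T}u(j\mid A-j).
\]
\end{lemma}

\begin{proof}
Write $u=h+\ell$, where $\ell(X)=(1-\kappa)\sum_{j\in X}u(\{j\})$. Then $h$ is submodular, and it is monotone by the curvature bound. Also $h(A)\le\kappa\,u(A)$, because $\sum_{j\in A}u(\{j\})\ge u(A)$. Hence
\[
h(T)\ \le\ h(A\cup T)\ \le\ h(A)+\sum_{j\in T\setminus A}h(j\mid A)\ \le\ \kappa\,u(A)+\sum_{j\in T}h(j\mid A-j).
\]
Now add $\ell(T)=\sum_{j\in T}\ell(j\mid A-j)$ to both sides.
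\end{proof}

\subsection{Prices}

The market maintains an independent set $S$ and a positive price $p(j)$ for each $j\in S$. The prices of the remaining options are derived from these. If $S+j$ is independent, then $p(j)=0$. Otherwise $S+j$ contains a unique circuit $C$, and
\[
p(j)=\min_{f\in C-j}p(f).
\]
We write $p(T)=\sum_{j\in T}p(j)$. In the allocation problem, all options for one item have the same price, which is the price last paid for that item.

\begin{definition}
A {\em purchase} of an option $j$ is the following operation. If $j\notin S$ and $S+j$ contains a circuit $C$, remove from $S$ a cheapest element of $C-j$. Then, in all cases, put $j$ in $S$ and set its price to $\delta$ more than its price before the operation. The other elements of $S$ keep their prices.
\end{definition}

\begin{lemma}\label{lem:prices}
A purchase keeps $S$ independent, increases $p(S)$ by exactly $\delta$, and decreases the price of no option in $E$. Moreover, $p(I)\le p(S)$ for every independent set $I$.
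\end{lemma}

\begin{proof}
The first two claims are immediate. For $\theta>0$ let $S^\theta=\{f\in S:p(f)\ge\theta\}$. Since $S$ is independent, every $j\in E$ satisfies
\begin{equation}\label{eq:span}
p(j)\ge\theta\quad\Longleftrightarrow\quad j\in\spn(S^\theta).
\end{equation}
So for the third claim it suffices to show that no set $\spn(S^\theta)$ shrinks. This is clear unless the purchase of $j$ removes an element $f\in S^\theta$. In that case $C-j\subseteq S^\theta$, because $f$ is cheapest in $C-j$, and the new price of $j$ exceeds $\theta$. The new $S^\theta$ therefore contains $C-f$, and so it spans $f$.

Finally, if $I$ is independent, then \eqref{eq:span} gives $|\{j\in I:p(j)\ge\theta\}|\le|S^\theta|$. Integrating over $\theta>0$ yields $p(I)\le p(S)$.
\end{proof}

\subsection{Approximate Equilibria and an Upper Bound on OPT}

\begin{definition}\label{def:adm}
A state $(S,p,\alpha)$ is {\em admissible} if the following conditions hold for each agent $a$.
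\begin{enumerate}
\item No bundle is a bargain. For every $T\subseteq E_a$ with $u_a(T)>0$,
\[
w_a\ln\big(\alpha_a u_a(T)\big)\ \le\ w_a(c+\eta)+p(T)+2\delta|T| .
\]
\item She pays only for accrued utility. The options of $S_a$ can be ordered as $j_1,\dots,j_k$ so that for every $\ell$,
\[
p(j_\ell)\le w_a\,\phi(z_\ell),\qquad\text{where } z_\ell=\alpha_a\,u_a\big(j_\ell\mid\{j_1,\dots,j_{\ell-1}\}\big).
\]
\item She is within budget up to one option. In this order, if $k\ge1$, then $\alpha_a\,u_a(S_a-j_k)\le1+\eta$.
\end{enumerate}
Agent $a$ is {\em hungry} if $\alpha_a u_a(S_a)<1$. An {\em equilibrium} is an admissible state with no hungry agent.
\end{definition}

The next lemma plays the role of the upper bound by high prices in \cite{CG15,AMOV18}. It holds in every admissible state, and we will use this to bound the running time.

\begin{lemma}\label{lem:upper}
In every admissible state,
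\begin{align}
p(S)\ &\le\ \frac1K+\eta+\sum_a w_a\ln^+\big(\alpha_a u_a(S_a)\big),\label{eq:total}\\
\LP+\sum_a w_a\ln\alpha_a\ &\le\ \ln\rho(\kappa)+4\eta+\sum_a w_a\ln^+\big(\alpha_a u_a(S_a)\big).\label{eq:main}
\end{align}
In particular, every equilibrium satisfies $\ln\NSW(S)\ge\LP-\ln\rho(\kappa)-4\eta$.
\end{lemma}

\begin{proof}
Fix an agent $a$ with $S_a\ne\emptyset$, and put $r=z_1+\dots+z_{k-1}$ and $g=z_k$. The marginal utilities telescope. Hence $r+g=\alpha_au_a(S_a)$, and $r\le1+\eta$ by condition 3. By condition 2 and parts (a) and (c) of Lemma~\ref{lem:phi},
\[
p(S_a)\ \le\ w_a\Big(\frac rK+\phi(g)\Big)\ \le\ w_a\Big(\frac1K+\eta+\ln^+\big(\alpha_au_a(S_a)\big)\Big).
\]
The final bound also holds if $S_a=\emptyset$. Summing over the agents gives \eqref{eq:total}.

Let $y$ be an optimal solution of \eqref{eq:lp}, and let $x=\sum_{a,T}y_{aT}\mathbf 1_T$. Multiply condition 1 by $y_{aT}$ and sum over $a$ and $T$. This gives
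\[
\LP+\sum_aw_a\ln\alpha_a\ \le\ c+\eta+\sum_{j\in E}x_j\,p(j)+2\delta\sum_{j\in E}x_j .
\]
The vector $x$ is a convex combination of independent sets. So $\sum_jx_jp(j)\le p(S)$ by Lemma~\ref{lem:prices}, and $2\delta\sum_jx_j\le2\delta N=2\eta$. Substituting \eqref{eq:total} and using Lemma~\ref{lem:phi}(d) gives \eqref{eq:main}.

If no agent is hungry, then $\ln^+$ can be replaced by $\ln$ in \eqref{eq:main}, and the terms $w_a\ln\alpha_a$ cancel.
\end{proof}

\section{Algorithm to Compute an Equilibrium}
\label{sec:auction}

\subsection{The Auction}

\paragraph{High-Level Idea.}
We start with all rates low and nothing sold. Every step preserves admissibility and increases either the total price or one rate. We stop when nobody is hungry. The algorithm is given in Figure~\ref{fig:auction}.

Bids may be irrational, so the algorithm uses a rational {\em quote} $\tilde\beta_a(j)\in[\beta_a(j)-\delta,\ \beta_a(j)]$. A quote is computable in polynomial time. Indeed, $K$ can be approximated by bisection, and for each $z$ the value $\phi(z)$ is a 1-Lipschitz function of $K$ on $[1+\kappa,e]$.

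\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
$S=\textsc{UtilityAuction}(\eta)$

\smallskip
\textbf{Input:} Weights $w_a$, normalized utilities $u_a$, a matroid $\M$ and a curvature bound $\kappa$.

\textbf{Output:} The independent set of an equilibrium.
\begin{enumerate}
\item Set $S\leftarrow\emptyset$, and $\alpha_a\leftarrow1/U$ for every agent $a$.
\item While some agent is hungry, choose any hungry agent $a$ and do one of the following.
\begin{enumerate}
\item If some $j\in E_a$ has $\tilde\beta_a(j)\ge p(j)+\delta$, purchase any one such $j$.
\item Otherwise, raise her rate: $\alpha_a\leftarrow(1+\eta)\,\alpha_a$.
\end{enumerate}
\item Return $S$.
\end{enumerate}
\end{minipage}}
\caption{An Ascending Auction for Weighted Nash Social Welfare.}
\label{fig:auction}
\end{figure}

\paragraph{Correctness.}
We say that agent $a$ {\em acts} in a step if she is the agent chosen in that step. When other agents act, $\alpha_a$ is unchanged and $S_a$ can only lose elements.

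\begin{lemma}\label{lem:adm}
The state is admissible at the start and after every step.
\end{lemma}

\begin{proof}
Fix an agent $a$ and a time.

\emph{Condition 1.} If $a$ has never raised her rate, then $\alpha_au_a(T)\le1$. The left side of the condition is then at most 0, and the right side is nonnegative.

Otherwise, let $A$, $\alpha$ and $p'$ be her bundle, her rate and the prices just before her last raise. Her present rate is $\alpha_a=(1+\eta)\alpha$. She was hungry, so $\alpha\,u_a(A)<1$. Put $\zeta_j=\alpha\,u_a(j\mid A-j)$. No purchase was available to her, so
\[
w_a\phi(\zeta_j)\ \le\ p'(j)+2\delta\ \le\ p(j)+2\delta\qquad\text{for all }j\in E_a,
\]
where the second inequality holds by Lemma~\ref{lem:prices}. Lemma~\ref{lem:curv} gives $\alpha\,u_a(T)\le\kappa+\sum_{j\in T}\zeta_j$. By parts (b) and (a) of Lemma~\ref{lem:phi},
\[
w_a\ln\big(\alpha\,u_a(T)\big)\ \le\ w_ac+\sum_{j\in T}w_a\phi(\zeta_j)\ \le\ w_ac+p(T)+2\delta|T| .
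\]
Replacing $\alpha$ by $\alpha_a$ adds at most $w_a\eta$ to the left side.

\emph{Condition 2.} Order $S_a$ as $j_1,\dots,j_k$ by the time of the most recent purchase of each option. Let $A$ and $\alpha$ be her bundle and her rate just before the most recent purchase of $j_\ell$. Each of $j_1,\dots,j_{\ell-1}$ was last purchased earlier and is held now, so it has been held ever since. Hence $\{j_1,\dots,j_{\ell-1}\}\subseteq A-j_\ell$. The purchase set the price of $j_\ell$ to at most her bid, and this price has not changed since. Using $\alpha\le\alpha_a$, submodularity and the monotonicity of $\phi$, we get
\[
p(j_\ell)\ \le\ w_a\,\phi\big(\alpha\,u_a(j_\ell\mid A-j_\ell)\big)\ \le\ w_a\,\phi(z_\ell).
\]

\emph{Condition 3.} Suppose $S_a\neq\emptyset$. Let $A$ and $\alpha$ be her bundle and her rate just before the last step in which she acted. Then $\alpha\,u_a(A)<1$ and $\alpha_a\le(1+\eta)\alpha$. If that step was a raise, or the purchase of an option she no longer holds, then $S_a\subseteq A$. If it was the purchase of an option she still holds, then that option is $j_k$. In every case $S_a-j_k\subseteq A$, and so $\alpha_au_a(S_a-j_k)\le1+\eta$.
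\end{proof}

\paragraph{Running Time.}
Let $\Lambda=1+\lceil\log_2U\rceil$.

\begin{lemma}\label{lem:time}
Agent $a$ raises her rate at most $2\Lambda/(w_a\eta)$ times, and there are at most $2nN\Lambda/\eta$ purchases in all.
\end{lemma}

\begin{proof}
Since $\OPT>0$ and all positive utilities are at least 1, we have $\LP\ge0$. Consider a time at which $a$ is hungry, and apply \eqref{eq:main}. The term of $a$ on the right side is zero. For every other agent $b$ we have $\alpha_bU\ge1$, and therefore $\ln^+(\alpha_bu_b(S_b))\le\ln\alpha_b+\ln U$. After cancelling the terms $w_b\ln\alpha_b$ we are left with
\[
w_a\ln\alpha_a\ \le\ \ln\rho(\kappa)+4\eta+(1-w_a)\ln U .
\]
Only a hungry agent raises her rate, and a raise adds at most $\eta$ to $\ln\alpha_a$. Also $\alpha_aU=1$ at the start. So at all times
\begin{equation}\label{eq:rate}
w_a\ln(\alpha_aU)\ \le\ \ln2+5\eta+\ln U\ \le\ \Lambda .
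\end{equation}
Each raise increases $\ln(\alpha_aU)$ by $\ln(1+\eta)\ge\eta/2$. This proves the first claim.

By \eqref{eq:total} and \eqref{eq:rate}, at all times $p(S)\le1/K+\eta+n\Lambda\le2n\Lambda$. Each purchase increases $p(S)$ by $\delta=\eta/N$. This proves the second claim.
\end{proof}

\subsection{Approximation Guarantee}

The bound of Lemma~\ref{lem:time} is polynomial unless some weight is very small. We remove this dependence by mixing the weights with the uniform ones.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $\eps$ is rational. Put $\eta=\eps/24$ and $\gamma=\eta/\Lambda$, and run \textsc{UtilityAuction} with the weights
\[
w'_a=(1-\gamma)\,w_a+\frac\gamma n .
\]
We have $w'_a\ge\eta/(n\Lambda)$. By Lemma~\ref{lem:time}, the auction stops after
\[
O\Big(\frac{nN\Lambda}{\eps}+\frac{n^2\Lambda^2}{\eps^2}\Big)
\]
steps. Each step makes $O(N)$ value queries and $O(N^2)$ independence queries. Prices are polynomially bounded integer multiples of $\delta$, and each rate has the form $(1+\eta)^k/U$ with $k$ polynomially bounded. So the running time is polynomial.

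By Lemma~\ref{lem:adm}, the final state is an equilibrium for the weights $w'$. In particular, every agent has positive utility. Write $\NSW'$ and $\LP'$ for the objective and the LP optimum under $w'$. Lemma~\ref{lem:upper} gives
\[
\ln\NSW'(S)\ \ge\ \LP'-\ln\rho(\kappa)-4\eta .
\]
For any numbers $\lambda_1,\dots,\lambda_n\in[0,\ln U]$,
\[
\Big|\sum_a(w_a-w'_a)\lambda_a\Big|\ =\ \gamma\,\Big|\sum_aw_a\lambda_a-\frac1n\sum_a\lambda_a\Big|\ \le\ \gamma\ln U\ \le\ \eta .
\]
Apply this with $\lambda_a=\ln u_a(S_a)$, and again with $\lambda_a=\sum_Ty_{aT}\ln u_a(T)$ for a solution $y$ of \eqref{eq:lp} that is optimal under $w$. We obtain $\ln\NSW(S)\ge\ln\NSW'(S)-\eta$ and $\LP'\ge\LP-\eta$. Therefore
\[
\ln\NSW(S)\ \ge\ \LP-\ln\rho(\kappa)-\frac\eps4 .
\]
Since $\rho(\kappa)\le2$ and $\eps\le1$, we have $\rho(\kappa)\,e^{\eps/4}\le\rho(\kappa)+\eps$. This completes the proof.
\end{proof}

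If all items must be allocated, the unsold ones can be handed out arbitrarily. More generally, $S$ can be extended to a base of $\M$. By monotonicity, this does not decrease any utility.

\paragraph{Tightness.}
The factor 2 cannot be improved for the auction as stated. Take two agents of equal weight and four items $g_1,g_2,h_1,h_2$. For $a\in\{1,2\}$ let
\[
u_a(T)=\min\big\{1,\ |T\cap\{g_a,h_a\}|\big\}+|T\cap\{g_{3-a}\}| .
\]
Giving $\{h_a,g_{3-a}\}$ to agent $a$ yields NSW equal to 2.

Let the auction proceed in rounds, with equal bids receiving equal quotes. In each round, each agent $a$ purchases $g_a$ repeatedly, for as long as her quote allows. The two rates are then equal, and so are the prices of $g_1$ and $g_2$. Agent $a$ bids the same for $g_{3-a}$ as for $g_a$, and she bids zero for $h_1$ and $h_2$. So neither agent can purchase anything, and both raise their rates to end the round. The auction stops with $S_a=\{g_a\}$, and the NSW is 1. It remains 1 however the unsold items are handed out.

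\end{document}
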